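# Universality at interior square root zeros in the two-matrix model with a convex potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Hermitian two-matrix model with real analytic potentials $V$ and $W$, where $V$ is uniformly convex and $W$ grows faster than quadratically. We determine the local eigenvalue correlations of the first matrix at every interior point where its limiting density vanishes like a square root. The limit holds along all $n$, at rate $O(n^{-1/3})$, and in a general triple scaling regime. If the two one-sided square root constants agree, the limit is the kernel found by Duits and Geudens in the quartic/quadratic case. Otherwise it is a different kernel, from a family with one more parameter.

## 1 Introduction

The Hermitian two-matrix model is the probability measure
$$Z_n^{-1}\exp\big(-n\operatorname{Tr}(V(M_1)+W(M_2)-\tau M_1M_2)\big)\,dM_1\,dM_2. \tag{1.1}$$
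Duits and Geudens [DG] considered $V=x^2/2$ and $W=y^4/4+\alpha y^2/2$ near $(\alpha,\tau)=(-1,1)$, where the limiting density of $M_1$ has a square root zero inside its support. Along $n\equiv0 \bmod 6$ they found a new kernel $K_{\rm cr}$, built from a $4\times4$ Riemann-Hilbert (RH) problem for the Painlevé II equation. Liechty and Wang [LW] later wrote it as a double contour integral.

To our knowledge, $K_{\rm cr}$ has been derived from (1.1) only for this one family. For quadratic $V$, the matrix $M_1$ is a unitary ensemble plus an independent GUE matrix, and Duits [D, §5] left the critical behavior of such sums as an open problem. Claeys, Kuijlaars, Liechty and Wang [CKLW] found the local limits below the critical coupling, and the limiting density at the critical coupling. For non-quadratic $V$, the RH analysis of [DKM] needs an even $V$ and an even quartic $W$.

We treat every uniformly convex analytic $V$ and every analytic $W$ of superquadratic growth. We make no assumption on symmetry, degree, coupling strength, the number of cuts, or other singular points. The limit is universal, but it depends on the ratio of the two one-sided constants. Convexity of $V$ is the restriction that we have not been able to remove.

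The proof connects $M_2$ to $M_1$ by the heat equation and compares $M_2$ with a one-matrix model. Its core is an a priori estimate, obtained from compactness and the argument principle. Several ingredients are borrowed: the complex Burgers description of the limit [Ma, G], the double integral for Gaussian perturbations [CKW], the local parametrix of [CK], and the discretization of potentials by centers of mass [T].

## 2 Statement of results

### 2.1 Biorthogonal polynomials

We absorb $\tau$ into $M_2$, so that $\tau=1$. We assume that $V,W$ are real analytic on $\mathbb R$ and that
$$\inf_{\mathbb R}V''>0,\qquad W(y)/y^2\to\infty\quad\text{as }|y|\to\infty. \tag{2.1}$$
Let $p_k,q_k$ be polynomials of degree $k$ with $\int p_j\hat q_k\,dx=\delta_{jk}$, where $\hat q_k(x)=\int q_k(y)e^{-n(V(x)+W(y)-xy)}dy$. They exist [EMc], and the eigenvalues of $M_1$ form a determinantal process [EyM] with kernel
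$$K_n(x,x')=\sum_{k<n}p_k(x)\hat q_k(x').$$

### 2.2 Limiting mean density

**Proposition 2.1.** *The mean eigenvalue distributions of $M_1$ and $M_2$ converge weakly to compactly supported measures $\mu_1$ and $\mu_0$, respectively.*

The indices will be times. Existence of such limits goes back to [G]; we need the description of them that our proof gives. We call $x_*$ a *square root zero* if $\mu_1$ has a density $\rho_1$ near $x_*$ with
$$\rho_1(x)\sim c_\pm|x-x_*|^{1/2}\quad\text{as }x\to x_*\pm0,\qquad c_\pm>0. \tag{2.2}$$

### 2.3 Limiting kernel

**RH problem 2.2.** *Find a bounded-near-zero $2\times2$ function $\Psi(\zeta;\nu)$, analytic off the outward rays $\arg\zeta=\frac\pi6,\frac{5\pi}6,-\frac{5\pi}6,-\frac\pi6$, with respective jumps*
$$\Psi_-^{-1}\Psi_+=\begin{pmatrix}1&0\\1&1\end{pmatrix},\ \begin{pmatrix}1&0\\-1&1\end{pmatrix},\ \begin{pmatrix}1&1\\0&1\end{pmatrix},\ \begin{pmatrix}1&-1\\0&1\end{pmatrix},$$
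*and with $\Psi=(I+O(1/\zeta))e^{-i(\frac43\zeta^3+\nu\zeta)\sigma_3}$ as $\zeta\to\infty$.*

This is the problem for the Hastings-McLeod solution. It is uniquely solvable for $\nu$ in a complex neighborhood of $\mathbb R$, the solution is analytic in $\nu$, and the asymptotics are locally uniform in $\nu$ [FIKN, CK].

Let $\Psi_1,\Psi_2$ be the columns of the entire continuation of $\Psi$ from $|\arg\zeta|<\pi/6$. Put $\Phi=\Psi_1+\Psi_2$. Put $\chi=\Psi_2$ in the upper half plane and $\chi=-\Psi_1$ in the lower one. Then $\chi_+-\chi_-=\Phi$ on $\mathbb R$ and $\det(\Phi,\chi)=1$. For real $\nu$ and $\pm\operatorname{Im}\zeta\ge0$,
$$\Phi=O\big(e^{\mp i(\frac43\zeta^3+\nu\zeta)}\big),\qquad \chi=O\big(e^{\pm i(\frac43\zeta^3+\nu\zeta)}\big). \tag{2.3}$$

For real $\nu,\theta$ and $\kappa=\cot\omega$, $0<\omega<\pi$, define
$$K(u,v;\nu,\theta,\kappa)=\frac1{(2\pi i)^2}\int_{i\mathbb R}d\zeta\int_{\mathcal C}d\zeta'\,\frac{\det(\Phi(\zeta),\chi(\zeta'))}{\zeta-\zeta'}\,
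\frac{e^{\frac43\kappa\zeta^3+\theta\zeta^2-u\zeta}}{e^{\frac43\kappa\zeta'^3+\theta\zeta'^2-v\zeta'}}. \tag{2.4}$$
The line $i\mathbb R$ is oriented upwards. The contour $\mathcal C$ consists of the rays $\arg\zeta'=\pm\frac\omega2,\pm\frac{\omega+\pi}2$. Its upper half runs from right to left and its lower half from left to right. The integral converges by (2.3).

The main result is the following.

**Theorem 2.3.** *Assume (2.1) and let $x_*$ be a square root zero. Put*
$$\kappa=\frac{c_-^2-c_+^2}{2c_+c_-},\qquad \gamma^3=\frac{c_+c_-}{2\pi^2(c_+^2+c_-^2)^2},\qquad \beta=\int\frac{d\mu_1(s)}{x_*-s}.$$
*Then for $x=x_*+\gamma un^{-2/3}$ and $x'=x_*+\gamma vn^{-2/3}$, as $n\to\infty$ through all integers,*
$$\gamma n^{-2/3}e^{-n\beta(x-x')}K_n(x,x')=K(u,v;0,0,\kappa)+O(n^{-1/3}),$$
*uniformly for $u,v$ in compact subsets of $\mathbb R$.*

### 2.4 A triple scaling limit

Let $(V_n,W_n)\to(V,W)$ locally uniformly in a complex neighborhood of $\mathbb R$, with (2.1) holding uniformly. Let $x_*$ be a square root zero for $(V,W)$. We shall see that the density of $\mu_0$ has a double zero at $y_*=V'(x_*)-\beta$.

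Let $\rho_n$ be the density of the measure $\mu_0$ belonging to $(V_n,W_n)$, and let $D$ be a small fixed disk around $y_*$. The function $\rho_n$ continues analytically along $\partial D$, and we set
$$\psi_n(y)=\frac1{2\pi i}\oint_{\partial D}\frac{\rho_n(z)\,dz}{z-y},\qquad \Lambda_n(y)=W_n'(y)-\mathrm{p.v.}\!\int\frac{\rho_n(s)\,ds}{y-s}.$$
Here $\Lambda_n$ is continued analytically from the support to $D$. If the support has no gap in $D$, then $\psi_n=\rho_n$. Let $y_n$ be the minimum point of $\psi_n$ near $y_*$, and put $x_n=\Lambda_n(y_n)$, $\beta_n=V_n'(x_n)-y_n$ and
$$\gamma_n^3=\frac{\pi\psi_n''(y_n)}8,\quad \kappa_n=\frac{\Lambda_n''(y_n)}{8\gamma_n^3},\quad \nu_n=\frac{\pi n^{2/3}\psi_n(y_n)}{\gamma_n},\quad \theta_n=\frac{n^{1/3}\Lambda_n'(y_n)}{2\gamma_n^2}.$$

**Theorem 2.4.** *Suppose that $\nu_n$ and $\theta_n$ are bounded. Let $K_n$ be the kernel for $(V_n,W_n)$, and let $x=x_n+\gamma_nun^{-2/3}$ and $x'=x_n+\gamma_nvn^{-2/3}$. Then, uniformly for $u,v$ in compact sets,*
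$$\gamma_nn^{-2/3}e^{-n\beta_n(x-x')}K_n(x,x')=K(u,v;\nu_n,\theta_n,\kappa_n)+O(n^{-1/3}).$$

### 2.5 Comparison with the quartic/quadratic case

Take $V=x^2/2$, $W=y^4/4+\alpha y^2/2$ and $(\alpha,\tau)=(-1,1)+an^{-1/3}(2,1)+bn^{-2/3}(-1,2)$. The main theorem of [DG] says that $n^{-2/3}K_n(un^{-2/3},vn^{-2/3})$ tends to $K_{\rm cr}(u,v;\frac14(a^2-5b),-a)$ along $n\equiv0\bmod6$.

**Corollary 2.5.** *This limit holds along all $n$, with error $O(n^{-1/3})$, and*
$$K_{\rm cr}(u,v;s,t)=2^{2/3}K\big(2^{2/3}u,2^{2/3}v;\,2^{2/3}(2s-t^2),-2^{4/3}t,0\big).$$

A double integral representation of $K_{\rm cr}$ is due to [LW]. The parameter $\kappa$ cannot be removed, because
$$K(u,u;0,0,\kappa)\sim\frac{\sqrt{|u|\sin\omega}}{2\pi}\times\begin{cases}\sin(\omega/2),&u\to+\infty,\\ \cos(\omega/2),&u\to-\infty\end{cases} \tag{2.5}$$
(see Appendix A), while $K_{\rm cr}(u,u;s,t)$ is even in $u$. So for $c_+\ne c_-$ the limit is not an affine image of any Duits-Geudens process. Section 6.3 shows that every real $\kappa$ occurs, and gives examples in which neither potential is quadratic.

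### 2.6 Overview of the rest of the paper

Section 3 constructs a flow from $\mu_0$ to $\mu_1$. Section 4 contains estimates for the associated one-matrix model. Section 5 proves the a priori estimate, and Section 6 deduces the results.

## 3 The limiting flow

After rescaling $M_1,M_2$ and shifting $M_2$ we may assume $V''\ge1$ and $V(0)=V'(0)=0$. Then $U=V-x^2/2$ is convex and nonnegative. Put $w=W-y^2/2$. All constants are uniform over the pairs $(V_n,W_n)$, and we usually drop this index.

With $H_\delta(z)=(n/2\pi\delta)^{1/2}e^{-nz^2/2\delta}$, the *evolution* of a function $P$ is
$$f_t(z)=\int_{\mathbb R}P(x)e^{-nU(x)}H_{1-t}(x-z)\,dx,\qquad f_1=Pe^{-nU}.$$
It solves
$$\partial_tf+f''/2n=0,\qquad 0\le t\le 1. \tag{3.1}$$
For a measure $\mu_t$ we write $g_t(z)=\int\log(z-y)d\mu_t(y)$ and $G_t=g_t'$. We fix a large $A_0$ and put $I=[-A_0,A_0]$ and $A=4A_0$.

### 3.1 Far from the spectrum

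Let $\mu_1$ be any probability measure on $[-A,A]$. Define
$$\varphi_1=g_1-U,\qquad z_t(\xi)=\xi-(1-t)\varphi_1'(\xi),\qquad \varphi_t(z_t(\xi))=\varphi_1(\xi)-\tfrac{1-t}2\varphi_1'(\xi)^2. \tag{3.2}$$
For real $|\xi|>A$ we have $\varphi_1''<0$ and $z_t'\ge1$.

**Lemma 3.1.** *Let $\frac32A\le|\operatorname{Re}\xi|\le8A$, let $\operatorname{Im}\xi$ be small, and put $z=z_t(\xi)$. Deform $\mathbb R$ to the horizontal segment $|x-\xi|\le A/4$, two vertical connectors and the rest of $\mathbb R$. With $E(x)=-U(x)-\frac{(x-z)^2}{2(1-t)}-\varphi_t(z)$, the quantity $-\frac{|x-\xi|^2}{4(1-t)}$ bounds from above*

- *$\operatorname{Re}(g_1+E)(x)$ on the segment, and*
- *$\log(\max(|x|,|\xi|)+A)+\operatorname{Re}E(x)$ on the rest of the contour.*

*Proof.* We have
$$g_1(\xi)+E(x)=-[U(x)-U(\xi)-U'(\xi)(x-\xi)]-G_1(\xi)(x-\xi)-\tfrac{(x-\xi)^2}{2(1-t)}.$$
On the segment, $\operatorname{Re}U''\ge-\frac18$ and $|G_1'|\le\frac18$, which gives the first bound. Elsewhere $d=|x-\xi|\ge A/4$. There the bracket has real part at least $-d$ by convexity, $|G_1(\xi)|\le1$, and the logarithm exceeds $\operatorname{Re}g_1(\xi)$ by at most $\log(6+d)$. Since $A$ is large, the second bound follows. ∎

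We use two consequences. If $|P(x)|\le N(\max(|x|,|\xi|)+A)^n$ on the contour, then
$$|f_t(z)|e^{-n\operatorname{Re}\varphi_t(z)}\le C\sup_{\rm segment}|Pe^{-ng_1}|+Ce^{-n}N. \tag{3.3}$$
If $P$ is monic of degree $n$ and $\mu_1$ is its normalized zero counting measure, Laplace's method gives, uniformly in $t$,
$$f_t(z)=e^{n\varphi_t(z)}\big(z_t'(\xi)^{-1/2}+o(1)\big). \tag{3.4}$$

### 3.2 Construction of the flow

Put $J_t=[z_t(-7A),z_t(7A)]$.

**Proposition 3.2.** *There are $\eta_0>0$, probability measures $\mu_t$ and functions $S_t$, $0\le t\le1$, with the following properties.*

*(a) $S_t$ is analytic and uniformly bounded in the $\eta_0$-neighborhood of $J_t$, is real on $J_t$, and $S_1=-U$. The support of $\mu_1$ lies in $[-A,A]$, and that of $\mu_t$ lies in $[z_t(-\frac32A),z_t(\frac32A)]$.*

*(b) Off this interval, $\varphi_t=g_t+S_t$ solves $\partial_t\varphi+\frac12\varphi'^2=0$. It agrees with (3.2) for $\frac74A\le|\operatorname{Re}\xi|\le7A$.*

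*(c) $\tilde S=S_0+y^2/2$ satisfies $|\tilde S'|\le8A$ on $J_0$. The measure $\mu_0$ is the equilibrium measure on $I$ for $Q=w-S_0=W-\tilde S$, and it is supported in $\frac12I$.*

We call such a family a *flow*. Proposition 2.1 will identify its endpoints with the measures of Section 2.

*Proof.* We use an auxiliary size $m$ in place of $n$ and let $m\to\infty$.

*Step 1: zeros.* Choose a real polynomial $P\neq0$ of degree at most $m$ whose evolution satisfies $\int_If_0y^ke^{-mw}dy=0$ for $k<m$. Then $f_0$ changes sign at least $m$ times in $I$. By Descartes' rule for Laplace transforms [PS, Part V], the number of real zeros of $f_t$, with multiplicity, is at most the number of sign changes of $f_{t'}$ for $t'>t$. Hence every $f_t$ has exactly $m$ real zeros, all simple, and we may take $P$ monic of degree $m$.

Let $x_j$ be the zeros of $P$ and $y_j\in I$ those of $f_0$. Then $Pe^{-mV}$ is orthogonal to each $e^{mxy_j}$, and so to $\det(e^{mx_iy_j})$ with one $x_l$ replaced by $x$. By the Harish-Chandra-Itzykson-Zuber formula this determinant is a constant times $p(x)J(x)$, where $p=P/(x-x_l)$, $J>0$ and $|J'/J|\le mA_0$. Thus $x_l$ is the mean of the probability density proportional to $p^2Je^{-mV}$.

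For $|x|\ge1$ we have $|p(x)|\le(C|x|)^m\|p\|_{L^2[-1,1]}$, and $V\ge x^2/2$. So this density is at most $e^{-m|x|}$ for $|x|\ge3A_0$. Therefore $|x_l|\le A$.

Let $\mu_t$ be the normalized counting measure of the real zeros of $f_t$. By (3.4), these zeros never cross $z_t(\pm\frac32A)$.

*Step 2: derivative bounds.* Write $f_t=e^{m(g_t+S_t)}$, with $S_t$ real analytic. By (3.1) the zeros move according to $\dot x_j=\frac1m\sum_{k\ne j}(x_j-x_k)^{-1}+S_t'(x_j)$, and
$$-\partial_tS=\tfrac12S'^2+\int\frac{S'(z)-S'(y)}{z-y}\,d\mu_t(y)+\frac{S''}{2m}. \tag{3.5}$$
Put $s_k=S^{(k)}$, $k\ge2$. The $k$-th derivative of the integrand is $\int_0^1\lambda^ks_{k+2}(y+\lambda(z-y))d\lambda$. With $\sigma(\lambda)=s_k(y+\lambda(z-y))$, it equals
$$(z-y)^{-2}\Big[\sigma'(1)-k\sigma(1)+k(k-1)\int_0^1\lambda^{k-2}\sigma\,d\lambda\Big].$$
This is nonpositive if $z$ is an interior maximum point of $s_k$ on $J_t$. At such a point we therefore have $-\partial_ts_k\le\frac12(S'^2)^{(k)}$, and the reverse inequality holds at minima.

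For $k=2$ the right side is $s_2^2$. At $t=1$ we have $s_2=-U''\le 0$. At the ends of $J_t$, (3.4) gives $s_2=\varphi_t''-G_t'+o(1)$, where $\varphi_t''=-(1-t+1/|\varphi_1''|)^{-1}$ and $0<-G_t'<\frac14$. Comparison with solutions of the Riccati equation yields, for some fixed $\epsilon>0$,
$$-(1-t+\epsilon)^{-1}\le s_2\le(1+t)^{-1}\quad\text{on }J_t. \tag{3.6}$$

Choose $C_0>\sup|s_2|$ and put $B_k=C_0(k-1)!\,b(t)^{k-2}/(k-1)^2$, where $b(t)=b_1e^{K(1-t)}$. By (3.4) and Cauchy's estimates, $|s_k|<B_k$ at $t=1$ and at the ends of $J_t$ if $b_1$ is large. Suppose $k\ge3$ and $|s_j|\le B_j$ for $2\le j<k$. If $|s_k|$ first reaches $B_k$, as $t$ decreases, at an interior point, then there
$$-\partial_t|s_k|\le kC_0B_k+\tfrac12\sum_{j=2}^{k-2}\binom kjB_{j+1}B_{k-j+1}\le CkB_k.$$
For large $K$ this is less than $-\partial_tB_k=(k-2)KB_k$, a contradiction. So $|s_k|\le B_k$ for all $k\ge2$. Since $S_t$ and $S_t'$ are bounded at the ends of $J_t$, the function $S_t$ is analytic and bounded in a neighborhood of $J_t$ of fixed width.

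*Step 3: the limit.* By (3.5) and (3.1), $S_t$ and (off the interval in (a)) $g_t$ are uniformly Lipschitz in $t$. A subsequential limit satisfies (a) and (b). By (3.6), $\tilde S$ is convex. At the ends of $J_0$ we have $\tilde S'=\pm7A-G_0$, so $|\tilde S'|\le8A$.

The polynomial $e^{mg_0}$ is the monic orthogonal polynomial of degree $m$ on $I$ for the weight $e^{-m(w-S_0)}$. Its zero distribution therefore tends to the equilibrium measure for $Q$ [ST, Ch. III]. Thus
$$2\operatorname{Re}g_0-Q\le\ell\ \text{ on }I,\quad\text{with equality on }\operatorname{supp}\mu_0. \tag{3.7}$$
Averaging over $[-1,1]$ gives
$$\tilde S(0)\le\ell+C_1A_0, \tag{3.8}$$
with $C_1$ independent of $A_0$. Then (3.7) gives $W\le C_1'A_0^2$ on the support. So the support lies in $\frac12I$ when $A_0$ is large. ∎

By the uniform bounds, flows for $(V_n,W_n)$ converge along subsequences to flows for $(V,W)$. By (b), $\varphi_t'$ is constant along the *characteristics* $\dot z=\varphi_t'(z)$, which are straight lines.

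### 3.3 Square root zeros

By [DKMc], $q=(G_0-Q'/2)^2$ is analytic near $I$, and $\mu_0$ has density $\pi^{-1}\sqrt{\max(-q,0)}$. In the upper half plane put
$$X(y)=y+\varphi_0'(y)=\Lambda(y)+\sqrt{q(y)},\qquad \Lambda=W'-Q'/2.$$
The characteristic starting at $y$ is $y+t(X(y)-y)$.

**Lemma 3.3.** *The measure $\mu_1$ of a flow satisfies (2.2) if and only if, for some real $y_*$,*
$$X(y)=x_*+b(y-y_*)^2+O(|y-y_*|^3),\qquad b=|b|e^{-i\omega},\quad 0<\omega<\pi. \tag{3.9}$$
*In that case $\pi|b|^{1/2}(c_+,c_-)=(\sin\frac\omega2,\cos\frac\omega2)$ and $y_*=V'(x_*)-\beta$.*

*Proof.* Assume (2.2), and take $x$ near $x_*$ with $\operatorname{Im}x>0$. Then $\operatorname{Im}\varphi_1'(x)$ is small. The backward characteristic from $x$ stays in the upper half plane, since $\operatorname{Im}\varphi_t'(z)\le C\operatorname{Im}z$. It stays close to $\mathbb R$, and it cannot meet the characteristics $z_t(\xi)$ with $|\operatorname{Re}\xi|\ge2A$. So it reaches time $0$, at $y(x)=V'(x)-G_1(x)$, and $X(y(x))=x$.

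Near every real point $y_0$, the function $X$ is a nonconstant convergent series in $(y-y_0)^{1/2}$. The cluster set of $y(x)$ as $x\to x_*$ is real, connected and contained in $\{X=x_*\}$. So it is a single point $y_*$.

Write $X-x_*\sim b(y-y_*)^a$. The map $y(x)$ sends a half disk at $x_*$ asymptotically onto a sector of opening $\pi/a$ in the upper half plane, and $\operatorname{Im}y(x+i0)=\pi\rho_1(x)$. Hence $a\ge1$, and $a=1$ would give $\rho_1=O(|x-x_*|)$. For $a>1$ one side of the sector is not real, and (2.2) forces $a=2$. Since $c_\pm>0$, neither side is real, so $b\notin\mathbb R$. Finally $-\operatorname{Im}X(y+i0)/\pi$ is the density of $\mu_0$. So $\operatorname{Im}b<0$, $q$ has a zero of order four, and (3.9) holds.

Conversely, under (3.9) the forward characteristics from points near $y_*$ with $\operatorname{Im}X>0$ show that $V'-G_1$ is the local inverse of $X$. This gives (2.2) and the stated constants. ∎

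## 4 Estimates for the one-matrix model

In this section $g=g_0$ and $\mu=\mu_0$. Let $\pi_k$ be the orthonormal polynomials in $L^2(I,e^{-nQ})$, with norm $\|\cdot\|$. Let $\Pi$ be the orthogonal projection onto polynomials of degree $<n$, and let $a_n\le A_0$ be the recurrence coefficient. Put
$$c_k(s)=\int_I\frac{\pi_ke^{-nQ}}{s-y}dy,\qquad \mathbf p=\binom{\pi_n}{a_n\pi_{n-1}},\qquad \mathbf c=\binom{c_n}{a_nc_{n-1}},$$
and $\mathcal R(s,s')=\det(\mathbf p(s),\mathbf c(s'))$. By the Christoffel-Darboux formula, $\Pi$ maps $1/(s'-s)$, as a function of $s$, to $(\mathcal R(s,s')-1)/(s-s')$. So if $\Gamma$ is a positively oriented loop around $I$ and $F$ is bounded on $\Gamma$, then inside $\Gamma$
$$\frac1{2\pi i}\oint_\Gamma\frac{F(s')\mathcal R(s,s')}{s'-s}ds'=(1-\Pi)\Big[\frac1{2\pi i}\oint_\Gamma\frac{F(s')}{s'-s}ds'\Big]. \tag{4.1}$$

### 4.1 Global bounds

**Lemma 4.1.** *Let $d=\min(1,\operatorname{dist}(s,I))$. For polynomials $p$ of degree at most $n$ and for $k=n-1,n$,*
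$$|p(s)|\le Cd^{-C}e^{n\operatorname{Re}g(s)-n\ell/2}\|p\|,\qquad |c_k(s)|\le Cd^{-C}e^{-n\operatorname{Re}g(s)+n\ell/2},$$
*where the second bound is for $s$ in bounded sets.*

*Proof.* On $I$, the function $|q|$ is comparable to the modulus of a polynomial of bounded degree. So $\mu$ has bounded density and boundedly many components $E_0,E_1,\dots$, and we may assume $\mu(E_0)\ge1/C$. For intervals $J\subset J'$ in one component,
$$C^{-1}(|J|/|J'|)^C\le\mu(J)/\mu(J')\le C|J|/|J'|. \tag{4.2}$$
Let $m_i$ be the normalized restriction of $\mu$ to $E_i$. On $I$, each potential $\int\log|x-y|dm_i(y)$ is bounded above, and that of $m_0$ is bounded.

Round the masses $n\mu(E_i)$, $i\ne0$, *up* to integers $k_i$, and choose $k_0$ so that the total is $n-1$. Cut each $k_im_i$ into intervals $I_j$ of mass one, and let $T$ be the monic polynomial vanishing at their centers of mass $\xi_j$.

Fix a component and a point $x\in I$, and let $I_l$ be the interval of that component nearest to $x$. Consider the errors $\log|x-\xi_j|-k_i\int_{I_j}\log|x-y|dm_i(y)$. By (4.2), those with $|j-l|\le1$ are bounded above. By Taylor's formula, the others are $O(r_j^2)$ with $r_j=|I_j|/\operatorname{dist}(x,I_j)$. By (4.2), $r_j\le C|j-l|^{-1/C}$, and the $r_j$ have a bounded sum over each dyadic block of $|j-l|$. So the errors sum to at most $C$, and $|T|\le Ce^{n\operatorname{Re}g}$ on $I$.

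The counting function of the zeros of $T$ differs from that of $n\mu$ by $O(1)$. Hence $|T(s)|\ge C^{-1}d^Ce^{n\operatorname{Re}g(s)}$ on bounded sets. Orthogonality gives
$$c_k(s)=T(s)^{-1}\int_I\frac{T\pi_ke^{-nQ}}{s-y}dy.$$
The bound on $c_k$ now follows from Cauchy-Schwarz and (3.7).

Next round *down*, choose the total mass $n+1$, and put $T^*(s)=\exp(-\sum k_i\int\log(s-y)dm_i(y))$. This function is single-valued off $\operatorname{supp}\mu$. Its boundary values are $O(e^{-n\operatorname{Re}g})$, and $|T^*(s)|^{-1}\le Cd^{-C}(1+|s|)e^{n\operatorname{Re}g(s)}$. Since $pT^*$ vanishes at infinity, it is the Cauchy integral of its jump across the support. There $\operatorname{Re}g=(Q+\ell)/2$, so Cauchy-Schwarz gives the bound on $p$. ∎

We will also use that $\log(1/d)$ is integrable on circles. By subharmonicity, the factor $d^{-C}$ in the bound on $p$ may therefore be replaced by $e^{n}$.

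### 4.2 Local parametrix

Assume (3.9) for the limiting flow, and let $\nu_n$ be bounded. Put $\Omega(s)=n\pi\int_{y_n}^s\psi_n$, and let $\mathfrak h=\pm\operatorname{Im}\Omega$ for $\pm\operatorname{Im}s\ge0$. As in [CK], define
$$\zeta(s)=\Big(\frac{3\pi n}4\int_{y_n}^s(\psi_n-\psi_n(y_n))\Big)^{1/3},\qquad \nu(s)=\frac{n\pi\psi_n(y_n)(s-y_n)}{\zeta(s)}.$$
Then $\Omega=\frac43\zeta^3+\nu\zeta$, with $\zeta(s)=\gamma_nn^{1/3}(s-y_n)(1+O(s-y_n))$ and $\nu(s)=\nu_n+O(s-y_n)$. Write $\Phi[s]=\Phi(\zeta(s);\nu(s))$, and similarly $\chi[s]$.

**Lemma 4.2.** *In a fixed disk around $y_*$,*
$$n\operatorname{Re}(g-Q/2-\ell/2)=\mathfrak h+O(1), \tag{4.3}$$
*the bounds of Lemma 4.1 for $\mathbf p$ and $\mathbf c$ hold without the factor $d^{-C}$, and*
$$\mathcal R(s,s')=e^{n(Q(s)-Q(s'))/2}\Big[\det(\Phi[s],\chi[s'])+O\big(|s-s'|e^{\mathfrak h(s)-\mathfrak h(s')}\big)\Big]. \tag{4.4}$$

*Proof.* The function $q$ has four zeros in $D$, all tending to $y_*$. Let $\tilde\rho=i(G_0-Q'/2)/\pi$ in the upper half disk. If the support has no gap in $D$, then $\tilde\rho$ extends by reflection and equals $\psi_n$, and (4.3) holds without error.

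Otherwise let $(a,a')$ be a gap. By (3.7) and Rolle's theorem, $\tilde\rho$ vanishes at some $e\in(a,a')$, which is a double zero of $q$. This accounts for all four zeros. So there is one gap, and
$$\tilde\rho=k(s)(s-e)\sqrt{(s-a)(s-a')},$$
with $k$ analytic and positive on the diameter, bounded away from zero. Expanding the square root gives $\min\psi_n\le-c(a'-a)^2$, so $a'-a=O(n^{-1/3})$. The difference $\tilde\rho-\psi_n$ is the Cauchy integral over $(a,a')$ of a jump of size $O((a'-a)^2)$, whose integral is zero by (3.7). Its primitive is therefore $O((a'-a)^3)=O(1/n)$. This proves (4.3).

As in (2.3), $\Phi[s]=O(e^{\mathfrak h})$ and $\chi[s]=O(e^{-\mathfrak h})$. Here we use that $\mathfrak h\ge-C$ when $\zeta$ is within angle $\pi/6$ of the real axis. Since $\mathbf c_+-\mathbf c_-=-2\pi i\,\mathbf pe^{-nQ}$, the matrix
$$E=\Big(\mathbf pe^{-nQ/2},\ -\tfrac1{2\pi i}\mathbf ce^{nQ/2}\Big)\,(\Phi[s],\chi[s])^{-1}$$
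is analytic in $D$, with determinant $-1/2\pi i$. Lemma 4.1 and (4.3) give $|E|\le C|\operatorname{Im}s|^{-C}$. By subharmonicity of $\log|E|$, the matrix $E$ is bounded in a smaller disk. So $E(s')^{-1}E(s)=I+O(s-s')$, and the remaining claims follow. ∎

## 5 An a priori estimate

We use the flow of the $n$-th pair, along a subsequence on which these flows converge. The *amplitude* of a function $F$ at time $t$ is $Fe^{-n\varphi_t}$.

### 5.1 Contours

Let $\eta(t)=\eta e^{\lambda t}$, with $\lambda$ large and then $\eta$ small. For $1\le r\le2$ let $B_t(r)$ be the rectangle
$$|\operatorname{Im}z|<r\eta(t),\qquad z_t(-\xi)<\operatorname{Re}z<z_t(\xi),\qquad \xi=(4r-2)A+t.$$
Put $R_t=\overline{B_t(2)}\setminus B_t(1)$.

In the upper half plane $\operatorname{Im}G_t<0$ and $|\operatorname{Im}S_t'|\le C\operatorname{Im}z$, and we have $z_t'\ge1$. So characteristics cross each $\partial B_t(r)$ transversally and inwards as $t$ increases. More precisely, let $z\in R_t$ with $\operatorname{Im}z\ge\eta(t)$, and let $z^-$ be the point of its characteristic at time $t-\delta$. For small $\delta$,
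$$\operatorname{Im}z^-\ge\eta(t-\delta)+\delta\big(|\operatorname{Im}G_{t-\delta}(z^-)|+\eta\big). \tag{5.1}$$

We also need a way to invert (3.1). Put $k_t(s)=-i\big(\frac n{2\pi(t_1-t)}\big)^{1/2}e^{n(s-z)^2/2(t_1-t)}$, so that $\partial_tk=k''/2n$. Let $b_+(t)$ and $b_-(t)$ move above and below $z$, with $\operatorname{Re}(b_\pm(t_1)-z)^2<0$. Differentiating $\int_{b_-}^{b_+}fk\,ds$ in $t$ gives, for a solution $f$ of (3.1),
$$f_{t_1}(z)=\int_{b_-(t_0)}^{b_+(t_0)}f_{t_0}k_{t_0}\,ds+\int_{t_0}^{t_1}\Big[\dot bfk+\frac{fk'-f'k}{2n}\Big]_{b=b_-(t)}^{b=b_+(t)}dt. \tag{5.2}$$

### 5.2 The source

In the setting of Theorem 2.4 let $h_t(z)=e^{-nU(x')}H_{1-t}(x'-z)$ and $M=|h_0(y_n)|e^{-n\operatorname{Re}\varphi_0(y_n)}$.

For the limiting flow, take a small sector with vertex $y_*$ and angles between $\frac\omega2+\epsilon_0$ and $\frac{\omega+\pi}2-\epsilon_0$, with $\epsilon_0$ small. It is fixed before $\eta$. On it, $y\mapsto z=y+t(X(y)-y)$ is injective, since its derivative has positive real part. Also $\operatorname{Im}z$ increases along its rays. Let $\Sigma_t$ be the image, translated by $y_n-y_*=o(1)$, together with its mirror image in $\mathbb R$. We refer to the images of the bounding rays as *edges*, and to the image of the bisector as the *middle curve*.

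Along these characteristics,
$$\varphi_t(z)+\frac{(z-x_*)^2}{2(1-t)}=\varphi_0(y)+\frac{(y-x_*)^2}2+\frac{t(X(y)-x_*)^2}{2(1-t)}.$$
Let $\Theta_t(z)$ be the real part of the left side minus its value at the vertex. By (3.9), with $\varrho=|y-y_*|$,
$$\pm\Theta_t\ge c\varrho^3+\frac{ct\varrho^4}{1-t}\qquad(+\text{ on the edges},\ -\text{ on the middle curve}). \tag{5.3}$$
Off the real axis, the amplitude of $h_t$ has modulus $M(1-t)^{-1/2}e^{-n\Theta_t+o(n)/(1-t)}$. Also $M=e^{-n\operatorname{Re}g_1(x_*)+o(n)}$.

Hence there are $\delta_1,c_0,L>0$ such that the amplitude of $h_t$ is at most $e^{-2c_0n}M$ at the following points.

1. Points within $4L$ of the edges, with $\eta/2\le|\operatorname{Im}z|\le3\eta(t)$. This is (5.3).
2. For $t\ge1-2\delta_1$, points outside $\Sigma_t$ within $4L$ of $R_t$. There $\operatorname{Re}(z-x_*)^2\ge c$.
3. Points $z_t(\xi)$ of $R_t$ with $|\operatorname{Re}\xi|\ge3A$. This is Lemma 3.1 at the point $x'$.

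At time $0$ we need more precision. With $\zeta=\gamma_nn^{1/3}(s-y_n)$, Taylor's formula gives
$$\begin{aligned}n\Big[\tfrac12Q+S_0+\tfrac12(\cdot-x)^2\Big]_{y_n}^s&=\tfrac43\kappa_n\zeta^3+\theta_n\zeta^2-u\zeta+O(n^{-1/3}|\zeta|^4),\\ \Omega(s)&=\tfrac43\zeta^3+\nu_n\zeta+O(n^{-1/3}|\zeta|^4).\end{aligned} \tag{5.4}$$
By (4.3), with the signs as in (5.3), and for $x'$ as well as $x$,
$$\pm n\operatorname{Re}\Big[\varphi_0+\tfrac12(\cdot-x)^2\Big]_{y_n}^s\ge c|\zeta|^3-C. \tag{5.5}$$

We also allow the case *without source*, where $h=0$, $M=0$, $\Sigma_t=\emptyset$ and no critical point is assumed.

### 5.3 The estimate

Let $P$ be a real polynomial of degree $<n$, and put $\varepsilon=0$. Alternatively, let $P$ be such a polynomial plus the real or imaginary part (for real $x$) of $1/(x-z_0)$, where $z_0$ is fixed with $\operatorname{Im}z_0>1$, and put $\varepsilon=e^{-n\operatorname{Re}g_1(z_0)}$. Let $f_t$ be the evolution of $P$. Define $F_t=f_t$ in $\Sigma_t$ and $F_t=f_t-h_t$ elsewhere, and
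$$N=\max\Big(\sup_t\sup_{R_t}|F_te^{-n\varphi_t}|,\ e^{-c_0n}M,\ \varepsilon\Big).$$
Let $B'=\{s\in B_0(\frac53):\operatorname{dist}(s,I)\ge\eta/2\}$ and $\Gamma=\partial B_0(\frac74)$. Let $\mathcal C_0$ be the edges of $\Sigma_0$ inside $\Gamma$, oriented like $\mathcal C$.

**Proposition 5.1.** *Suppose that $p_*$ is a real polynomial of degree $<n$ such that*
$$\int_{\mathbb R}(f_0-h_0)\,p\,e^{-nw}dy=\int_Ip_*\,p\,e^{-nQ}dy\qquad\text{whenever }\deg p<n. \tag{5.6}$$
*Then for large $n$,*
$$N\le C\Big(n^{-1/3}M+\varepsilon+\sup_{B'}|p_*e^{-ng_0}|\Big). \tag{5.7}$$
*Moreover, inside $\Gamma$,*
$$F_0e^{-nS_0}=Y+p_*+\frac1{2\pi i}\int_{\mathcal C_0}h_0(s')e^{-nS_0(s')}\frac{\mathcal R(s,s')}{s-s'}ds'+e, \tag{5.8}$$
*where $Y$ is the function (4.1) with $F=F_0e^{-nS_0}$, and $|e|\le Ce^{-n}Ne^{n\operatorname{Re}g_0}$.*

*Proof.* *Step 1: rough bounds.* By the maximum principle, $|Pe^{-ng_1}|\le CN$ outside $B_1(1)$ and away from $z_0,\bar z_0$. Hence $|P(x)|\le CN(\max(|x|,2A+2)+A)^n$ near $\mathbb R$. Shifting the contour in the definition of $f_t$ gives $|f_t(z)|\le N(C+C|z|)^n$ on $\mathbb R$ and in a fixed complex neighborhood of the rectangles. The same holds for $h_t$ if $t\le1-\delta_1$.

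Inside $B_t(1)$ we have the sharper bound
$$|F_t(z)|\le CN\,\big|e^{n(S_t(z)+g_t(z-2i\eta(t)))}\big|. \tag{5.9}$$
It holds on the boundary, because $\operatorname{Re}g_t(x+iy)$ increases with $|y|$. Without source, it follows from the maximum principle. For $t\ge1-2\delta_1$, apply the maximum principle to $f_t$ and use item 2.

For smaller $t$, the quotient of $F_t$ by the exponential in (5.9) jumps across the edges. The jump and its derivative are $o(N)$, after decreasing $c_0$ if necessary. For $|\operatorname{Im}z|\ge\eta/2$ this is item 1. Closer to the axis it follows from $\Theta_t\ge0$ and $\operatorname{Re}g_t(z-2i\eta(t))\ge\operatorname{Re}g_t(z)+c$. Subtract the Cauchy integral of the jump, taken slightly beyond the rectangle, and apply the maximum principle.

*Step 2: proof of (5.8).* For real $|y|\ge A_0$ we claim that
$$|f_0-h_0|e^{ny^2/2}\le CNe^{n(\tilde S(0)+C_1y^2)},$$
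with $C_1$ independent of $A_0$. Up to $y_1=z_0(\pm5A)$ this follows from (5.9), the definition of $N$ and $|\tilde S'|\le8A$. (Here $z_0(\cdot)$ is the map (3.2).) Beyond $y_1$, changing $y_1$ to $y$ multiplies the integrand of $f_0e^{ny^2/2}$ by $e^{nx(y-y_1)}$. By the Gaussian bound of Lemma 3.1, this costs at most $e^{n(5A|y-y_1|+|y-y_1|^2)}$. For $h_0$ use item 3 in the same way.

By (5.6), the polynomial $e=\Pi((f_0-h_0)e^{-nS_0})-p_*$ equals
$$-\sum_{k<n}\pi_k\int_{\mathbb R\setminus I}(f_0-h_0)\pi_ke^{-nw}dy.$$
Lemma 4.1 gives $|\pi_k(y)|\le C(|y|+A_0+2)^ne^{-n\ell/2}$ on $\mathbb R\setminus I$. With (3.8) and (2.1) we get $\|e\|\le Ne^{n\ell/2-2n}$, provided $A_0$ was chosen large enough. The remark after Lemma 4.1 now gives the bound on $e$.

Apply (4.1) to the analytic function $(f_0-h_0)e^{-nS_0}$. On $\Gamma$ write $f_0-h_0=F_0-h_0\mathbf 1_{\Sigma_0}$, and move the integral of the last term onto $\mathcal C_0$ by Cauchy's theorem in $\Sigma_0$. This gives (5.8).

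By Lemmas 4.1 and 4.2 and by (5.5), the integral in (5.8) is $O(n^{-1/3}Me^{n\operatorname{Re}g_0})$ on $B'$. For $s$ near $\mathcal C_0$, one first deforms the contour locally, using item 1.

*Step 3: the limiting amplitude vanishes.* Suppose that (5.7) fails. Along a subsequence, the bracket in (5.7) is then $o(N)$. The normalized amplitudes $a^{(n)}=F_te^{-n\varphi_t}/N$ have supremum $1$ over all the $R_t$. Their jumps across the edges tend to zero, and they satisfy
$$\partial_ta+\varphi'a'+\tfrac12\varphi''a+a''/2n=0.$$
By Cauchy's estimates, a further subsequence converges, uniformly in $t$ and away from $\partial R_t$. The limit $a_t$ is analytic in $z$ and solves the equation without its last term. So along characteristics $a$ is multiplied by a nonzero factor. In particular, either $a\equiv0$ or no $a_t$ vanishes identically.

Assume the latter. Choose $r\in(1,\frac53)$ such that $a_0$ and $a_1$ have no zeros on $\partial B_0(r)$ and $\partial B_1(r)$, respectively. Consider the winding number of $a_t$ along $\partial B_t(r)$.

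- At $t=1$ it is at most $-1$. Indeed $a_1$ is analytic outside $B_1(1)$ and vanishes at infinity, since $\deg P<n$ and $\varepsilon=o(N)$.
- At $t=0$ it is at least $0$. By (4.1), the real function $Y$ is orthogonal to all polynomials of degree $<n$, so it has at least $n$ zeros in $I$. By (5.8), $Ye^{-ng_0}/N\to a_0$ on the loop.
- It is nondecreasing in $t$. The zeros of $a_t$ move along characteristics, and so they cross the loop only inwards.

This is a contradiction, so $a\equiv0$.

It follows that $a^{(n)}\to0$ uniformly away from $\partial R_t$. At $t=1$, by the maximum principle, this holds everywhere near $\mathbb R$ outside $B_1(\frac54)$. At $t=0$ it holds on $B'$, by (5.8) and Lemma 4.1.

*Step 4: the boundary.* We show that $a^{(n)}\to0$ uniformly on all the $R_t$, which contradicts the normalization. Decrease $L$ so that $L\ll\eta$, and take $\delta\ll L^2$ with $\delta\le\delta_1$. Let $z\in R_t$, with $\operatorname{Im}z\ge0$ by symmetry.

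By items 1 and 2, within distance $2L$ of $z$ and for times within $\delta$ of $t$, the function $F$ agrees with one solution of (3.1) up to amplitude $o(N)$. This solution is $f$ or $f-h$, and it can be taken to be $f$ at times after $1-2\delta_1$. The rough bounds of Step 1 apply to it. There are three cases.

(i) *$z$ is on or beyond a vertical side of $B_t(\frac32)$.* Then (3.3), item 3 and the convergence at $t=1$ give $a^{(n)}\to0$.

(ii) *Otherwise, $\operatorname{Im}z\ge\frac32\eta(t)$.* Let $\delta'=\min(\delta,1-t)$, and let $z^+$ be the point of the characteristic at time $t+\delta'$. Write the solution at time $t$ as its convolution with $H_{\delta'}$ at time $t+\delta'$. Move the contour to the horizontal line through $z^+$, returning to $\mathbb R$ at distance $1$.

The part with $|s-z^+|>L$ contributes $O(Ne^{Cn-nL^2/4\delta'})$, which is negligible. On the remaining segment, $\operatorname{Re}[\varphi_{t+\delta'}(s)-(s-z)^2/2\delta']$ has second derivative at most $C-1/\delta'$, and its maximum $\operatorname{Re}\varphi_t(z)$ is at $z^+$. So $|a_t^{(n)}(z)|$ is at most $o(1)$ plus $C$ times the supremum of $|a^{(n)}_{t+\delta'}|$ on the segment. This tends to zero by Step 3.

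(iii) *$z\in B_t(\frac32)$.* Let $\delta'=\min(\delta,t)$, and let $z^-$ be the point of the characteristic at time $t'=t-\delta'$. Apply (5.2) with fixed endpoints $z^-\pm iL$. The boundary terms are negligible as in (ii). On the vertical segment, the exponent $\operatorname{Re}[\varphi_{t'}(s)+(s-z)^2/2\delta']$ is at most
$$\operatorname{Re}\varphi_t(z)-\big(\tfrac1{2\delta'}-C\big)|s-z^-|^2.$$
If $t'=0$, the segment lies in $B'$ and Step 3 applies. If $z$ is on or beyond a vertical side of $B_t(1)$, the segment stays away from $\partial R_{t'}$ and Step 3 applies again.

In the remaining case $\delta'=\delta$ and (5.1) holds. Put $j=\operatorname{Im}z^--\eta(t')\ge\delta\eta$. Near $z^-$ the amplitude tends to zero. On the rest of the segment above height $\eta(t')$ it is bounded, and the Gaussian factor is exponentially small.

At depth $d$ below that height we use (5.9). Its exponent exceeds $\operatorname{Re}\varphi_{t'}$ by at most $2d(|\operatorname{Im}G_{t'}(z^-)|+C(d+j))$. By (5.1), the total exponent minus $\operatorname{Re}\varphi_t(z)$ is therefore at most
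$$2d\Big(\frac j\delta-\eta\Big)-\frac{(d+j)^2}{2\delta}+C(d+j)^2\le-d\eta-\frac{(d-j)^2}{4\delta}.$$
Here we used $(d+j)^2\le8d^2+2(d-j)^2$, $d\le L$, and the smallness of $L$ and $\delta$. Since $j\ge\delta\eta$, the right side is at most a negative constant. So this part is negligible too, and the proof is complete. ∎

## 6 Proofs of the main results

### 6.1 Proof of Proposition 2.1

Fix any flow for $(V,W)$. We use Proposition 5.1 without source.

The function
$$P(x)=\int\frac{K_n(x,x')}{z_0-x'}dx'+\frac1{x-z_0}$$
is orthogonal to $\hat q_k$ for $k<n$. So its real and imaginary parts satisfy (5.6) with $p_*=0$, and $N\le C\varepsilon$. Hence $(x-z_0)P(x)e^{n(g_1(z_0)-g_1(x))}$ is bounded near $z_0$, where it equals $1$. Its derivative at $z_0$ is bounded, which means
$$\int\frac{K_n(z_0,x')}{z_0-x'}dx'=nG_1(z_0)+O(1).$$
Here $K_n(z_0,x')$ may be replaced by $K_n(x',x')$, because $(p_k(z_0)-p_k(x'))/(z_0-x')$ has degree $<k$ in $x'$. So the mean distribution of $M_1$ tends to $\mu_1$.

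Next fix $y'\in I$. Let $P$ be the polynomial of degree $<n$ with $\int f_0pe^{-nw}dy=p(y')$ whenever $\deg p<n$. The one-point function of $M_2$ at $y'$ is $f_0(y')e^{-nw(y')}$. Now (5.6) holds with the Christoffel-Darboux kernel $p_*(s)=\det(\mathbf p(s),\mathbf p(y'))/(s-y')$. So $N\le C|\mathbf p(y')|e^{-n\ell/2}$, and (5.8) gives
$$\big|f_0(y')e^{-nw(y')}-p_*(y')e^{-nQ(y')}\big|\le C|\mathbf p(y')|^2e^{-nQ(y')}+Ce^{-n}.$$
The right side has a bounded integral over $I$. Thus the mean distribution of $M_2$ is within $O(1/n)$, in total variation, of that of the one-matrix model with potential $Q$ on $I$. The latter tends to $\mu_0$. ∎

In particular, the functions $\psi_n$ and $\Lambda_n$ of Section 2.4 are those of any flow for $(V_n,W_n)$. By compactness of flows, they depend continuously on the potentials.

### 6.2 Proof of Theorems 2.3 and 2.4

It suffices to argue along subsequences on which the flows converge. By Proposition 2.1 and Lemma 3.3, the limiting flow satisfies (3.9).

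Take $P=K_n(\cdot,x')$. The reproducing property $\int P\hat q_k\,dx=\hat q_k(x')$ is (5.6) with $p_*=0$. Hence $N\le Cn^{-1/3}M$.

Apply (5.2) with $t_0=0$, $t_1=1$ and $z=x$. Let $b_+(t)$ be the point of the middle curve at height $\frac32\eta(t)$, and let $b_-=\overline{b_+}$. At these points $f=F$ has amplitude at most $N$. By (5.3) and Cauchy's estimate for $f'$, the boundary terms are exponentially small compared with
$$\mathcal M=Me^{n\operatorname{Re}\varphi_0(y_n)+n(y_n-x)^2/2}=\Big(\frac n{2\pi}\Big)^{1/2}e^{-nU(x')}e^{n((y_n-x)^2-(y_n-x')^2)/2}.$$

In the integral at time $0$, take the path along the two middle rays and insert (5.8). By Lemmas 4.1 and 4.2, $|Y|+|e|\le CNe^{n\operatorname{Re}g_0}$ on this path. By (5.5), these two terms contribute $O(n^{-1/6}\mathcal M)$. Therefore
$$K_n(x,x')e^{-nU(x)}=\frac{ne^{-nU(x')}}{(2\pi i)^2}\int ds\int_{\mathcal C_0}ds'\,\frac{\mathcal R(s,s')}{s-s'}\,\frac{e^{n(S_0(s)+(s-x)^2/2)}}{e^{n(S_0(s')+(s'-x')^2/2)}}+O(n^{-1/6}\mathcal M).$$

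Insert (4.4) and (5.4), and change variables to $\zeta=\gamma_nn^{1/3}(s-y_n)$ and $\zeta'=\gamma_nn^{1/3}(s'-y_n)$. By (5.5), the rescaled integrand is $O(e^{-c|\zeta|^3-c|\zeta'|^3}/|\zeta-\zeta'|)$. This is integrable, because the rays are distinct.

Three replacements turn it into the integrand of (2.4): dropping the error in (4.4), dropping the errors in (5.4), and replacing $\zeta(s),\nu(s)$ by $\zeta,\nu_n$. Each changes the integrand by at most $n^{-1/3}$ times a bound of the same form. Extending the rays to infinity costs an exponentially small error. The rays can then be rotated to those of (2.4), within the sectors of decay and without crossing. We obtain
$$K_n(x,x')=\frac{n^{2/3}}{\gamma_n}e^{n(V(x)-V(x')-y_n(x-x'))}\big(K(u,v;\nu_n,\theta_n,\kappa_n)+O(n^{-1/3})\big).$$
The exponential equals $e^{n\beta_n(x-x')}(1+O(n^{-1/3}))$. This proves Theorem 2.4.

For fixed potentials, $X=\Lambda-i\pi\psi$ near $y_*$. So (3.9) gives $\nu_n=\theta_n=0$ and $b=4\gamma^3(\kappa-i)$. Lemma 3.3 then gives the constants in Theorem 2.3. ∎

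### 6.3 Proof of Corollary 2.5, and examples

In the quartic/quadratic case $M_1$ can be integrated out. Before $\tau$ is absorbed, $M_2$ is a one-matrix model with potential $y^4/4+Ty^2/2$, where $T=\alpha-\tau^2$. Its density is
$$\frac1{2\pi}\Big(y^2+T+\frac{d^2}2\Big)\sqrt{d^2-y^2},\quad d^2=\tfrac23\big(\sqrt{T^2+12}-T\big),\qquad\text{for }T\ge-2,$$
and $\frac1{2\pi}|y|\sqrt{4-(y^2+T)^2}$ for $T<-2$. In both cases $x_n=y_n=\beta_n=\kappa_n=0$ and
$$\psi_n(0)=\frac{T+2}{2\pi\tau}+O((T+2)^2),\qquad \Lambda_n'(0)=\frac{\alpha+\tau^2}{2\tau^2}. \tag{6.1}$$
In the scaling of Section 2.5, $T+2=-(a^2+5b)n^{-2/3}+O(1/n)$. Up to $O(n^{-1/3})$, we get $\gamma_n=2^{-2/3}$, $\nu_n=-2^{-1/3}(a^2+5b)$ and $\theta_n=2^{4/3}a$. Theorem 2.4 gives convergence along all $n$, and comparison with [DG] along multiples of $6$ identifies the limit. ∎

*Every $\kappa$ occurs.* For $|y_0|<2$ put $T_0=1+y_0^2$ and
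$$Q'(y)=\big(y^3-2y_0y^2+(y_0^2-2)y+4y_0\big)/T_0.$$
This is the potential of [BE], with density $(y-y_0)^2\sqrt{4-y^2}/(2\pi T_0)$. Take $V=x^2/2$, $\tau^2=1/T_0$ and $W=Q+\tau^2y^2/2$. Since $Q''(y_0)=-2/T_0$, condition (3.9) holds, with $\kappa=y_0/\sqrt{4-y_0^2}$.

*Two non-quadratic potentials.* Let $V=x^2/2+\epsilon U_0$, with any convex real analytic $U_0$, and let $W=y^4/4+\alpha y^2/2$. Consider the map sending $(\alpha,\tau)$ to the values of $\psi$ and $\Lambda'$ at the minimum point of $\psi$. For $\epsilon=0$ it has a nondegenerate zero at $(-1,1)$, by (6.1). By continuity and degree theory it has a nearby zero for all small $\epsilon>0$. At that zero there is no gap, since a gap forces $\min\psi<0$. So (3.9) holds and Theorem 2.3 applies.

## Appendix A. Behavior of $K$ along the diagonal

We prove (2.5) for $u\to+\infty$; the other case is symmetric. Put $b=4(\kappa-i)$ and $F(\zeta)=b\zeta^3/3-\zeta$. The critical point $\zeta_0=b^{-1/2}$ lies on the ray $\arg\zeta=\omega/2$.

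Move the $\zeta$-contour in (2.4) to the vertical line through $\sqrt u\,\zeta_0$. Since $\det(\Phi,\chi)=1$, the residues at $\zeta=\zeta'$ contribute
$$\frac{\sqrt u\,\operatorname{Im}\zeta_0}\pi=\frac{\sqrt{u\sin\omega}}{2\pi}\sin\frac\omega2.$$

In the remaining integral, scale both variables by $\sqrt u$. By (2.3), it is bounded by a constant times
$$\sqrt u\iint e^{u^{3/2}\operatorname{Re}(F(\zeta)-F(\zeta'))}\frac{|d\zeta||d\zeta'|}{|\zeta-\zeta'|},$$
where $\operatorname{Re}F$ is extended to the lower half plane by reflection. On the upper half of the vertical line, $\operatorname{Re}F$ has a strict maximum at $\zeta_0$, because $\operatorname{Im}(b\zeta^2)$ changes sign only there. On the upper rays of $\mathcal C$ it equals $\cos\frac\omega2\,(|b|r^3/3-r)$ and $\sin\frac\omega2\,(|b|r^3/3+r)$, with $r=|\zeta'|$, so it has a strict minimum at $\zeta_0$. By dominated convergence, the remaining integral is $o(\sqrt u)$. ∎
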